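\documentclass{article}

\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}

\def\D{\mathcal D}
\def\G{\mathcal G}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\M{\mathsf M}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\<{\langle}
\def\>{\rangle}
\def\lone{\mathsf L^1}
\def\ltwo{\mathsf L^2}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\textbf{Absolute continuity for convolution operators without commutation assumptions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
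\maketitle

\begin{abstract}
M\u antoiu and Tiedra de Aldecoa confined the singular subspace of a convolution operator to the kernels of
operators built from real characters, assuming two commutation relations. We remove both relations for all
measures on [SIN] groups and for integrable functions on unimodular groups. On discrete groups we prove a
quantitative version in which walls may replace real characters. It gives purely absolutely continuous spectrum
for the standard Cayley graphs of closed orientable surface groups of genus at least two, non-abelian
right-angled Artin groups and infinite right-angled Coxeter groups, and for the regular hyperbolic tilings
$\{p,q\}$ with $p$ even and $q\ge4$.
\end{abstract}

%------------------------------------------------------------------------------
\section{Introduction}
%------------------------------------------------------------------------------

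A selfadjoint operator $H$ with spectral measure $E$ splits its Hilbert space into two reducing subspaces,
$$
\H=\H_{\rm ac}(H)\oplus\H_{\rm s}(H).
$$
A vector $f$ lies in the first one if the measure $\<f,E(\cdot)f\>$ has a density, and in the second one if this
measure is carried by a Lebesgue null set. The singular subspace $\H_{\rm s}(H)$ contains the closed span
$\H_{\rm p}(H)$ of the eigenvectors. The rest of it, the singular continuous part, is usually the hardest to
exclude.

Let $X$ be a locally compact group and let $H_\mu$ be the operator of convolution in $\ltwo(X)$ by a bounded
measure $\mu=\mu^*$. M\u antoiu and Tiedra de Aldecoa \cite[Thm.~2.2]{MT} studied $H_\mu$ by means of
\emph{real characters}, that is, continuous morphisms $\Phi:X\to\R$. They proved that
$\H_{\rm p}(H_\mu)\subset\ker(H_{\Phi\mu})$ if $\Phi\mu$ and $\Phi^2\mu$ are bounded and $\Phi\mu$ commutes with
$\mu$. They obtained the same inclusion for $\H_{\rm s}(H_\mu)$ if in addition $\Phi^3\mu$ is bounded and
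$\Phi\mu$ commutes with $\Phi^2\mu$. These conditions are restrictive. For the simple random walk on a surface
group of genus $g\ge2$ they force $\Phi=0$, and a Coxeter group has no nonzero real character at all.

We improve this theorem in two steps. First, we replace $-iH_{\Phi\mu}$ by its time average $V_\Phi$ and prove
that $\H_{\rm s}(H_\mu)\subset\ker(V_\Phi)$ under a first moment condition. This contains the theorem of
\cite{MT}. It requires no commutation if $X$ is [SIN] (for instance discrete), or if $X$ is unimodular and $\mu$
has a density. Second, on discrete groups we view a real character as a superposition of the walls $\{\Phi=\omega\}$,
and we allow other systems of walls. The outcome is a linear bound on the spectral measure of intervals. For
example, the adjacency operator of the surface group of genus $g\ge2$ is purely absolutely continuous, and its
spectral density is at most $g/(2g-2)$.

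The statements are collected in Section~\ref{sec-main} and the two theorems are proved in
Section~\ref{sec-proof}. Section~\ref{sec-ex} treats concrete classes of groups.

The closest earlier results that we know are the following. For finitely supported measures, the spectral type is
understood on virtually abelian and virtually free groups (see the introduction of \cite{Bor}). Absolute
continuity is also known for certain free products \cite{Bel} and wreath products \cite{Arr}. For surface groups
and right-angled Artin groups there are no eigenvalues, and Bordenave \cite{Bor}, refining \cite{BSV}, bounds the
spectral measure of a small interval $I$ by $O(1/\log(1/|I|))$. He also points out the lack of methods for
absolute continuity. Nachmias \cite{Nac} excludes eigenvalues for all regular hyperbolic tilings and notes the
same logarithmic bound. Such bounds do not exclude singular continuous spectrum. Becker and Oltman \cite{BO} find
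absolutely continuous spectrum on the tiling $\{4,5\}$ with a random potential, by an argument that uses the
randomness. On right-angled Coxeter groups, a form of absolute continuity appears as a hypothesis in \cite{BLS}.
The origins of our methods are indicated in Section~\ref{sec-comments}.

%------------------------------------------------------------------------------
\section{The main results}\label{sec-main}
%------------------------------------------------------------------------------

We first state a theorem for locally compact groups (LCG), and then a quantitative one for countable groups.

\subsection{Statement of the main results}

Let $X$ be a LCG with identity $e$ and a left Haar measure, and put $\H:=\ltwo(X)$. Scalar products are linear
in the second argument. We write $(L_yf)(x):=f(y^{-1}x)$ and $(R_yf)(x):=f(xy^{-1})$. For $\mu$ in the algebra
$\M(X)$ of bounded complex Radon measures, we set $H_\mu:=\int_X\d\mu(y)\,L_y$. We assume throughout that
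$\mu=\mu^*$, where $\mu^*(U):=\overline{\mu(U^{-1})}$. Then $H_\mu$ is bounded and selfadjoint, and $E$ denotes
its spectral measure. Recall that $X$ is of class [SIN] if $e$ has a base of neighbourhoods invariant under
conjugation. Such groups are unimodular, and they include all discrete groups.

For a real character $\Phi$ with $\Phi\mu\in\M(X)$, consider the bounded selfadjoint operators
$$
K_\Phi:=-iH_{\Phi\mu},\qquad K_\Phi(t):=\frac1t\int_0^t\d s\,\e^{isH_\mu}K_\Phi\e^{-isH_\mu}\quad(t>0).
$$

\begin{Definition}\label{tame}
A real character $\Phi$ is \emph{tame for $\mu$} if $\Phi\mu\in\M(X)$ and at least one of the following holds:
\begin{enumerate}
\item[(a)] $(\Phi\mu)\ast\mu=\mu\ast(\Phi\mu)$;
\item[(b)] $X$ is of class {\rm[SIN]};
\item[(c)] $X$ is unimodular and $\mu$ has a density $a\in\lone(X)$.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{velocity}
Let $X$ be a LCG and let $\mu=\mu^*\in\M(X)$. If $\Phi$ is tame for $\mu$, then $K_\Phi(t)$ has a strong limit
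$V_\Phi$ as $t\to\infty$. Moreover,
$$
\H_{\rm s}(H_\mu)\subset\bigcap_{\Phi\ {\rm tame\ for}\ \mu}\ker(V_\Phi).
$$
\end{Theorem}

Now let $X$ be countable and discrete. All the vectors $\delta_x=R_x\delta_e$ have the same spectral measure
$$
\nu:=\<\delta_e,E(\cdot)\delta_e\>,
$$
so $H_\mu$ is purely absolutely continuous exactly when $\nu$ has a density. Let $(\Omega,\d\omega)$ be a
$\sigma$-finite measure space with a measure preserving right action of $X$. A \emph{covariant family} is a
weakly measurable family $T=(T_\omega)_{\omega\in\Omega}$ of operators in $\H$ such that
$$
\|T\|:=\sup_\omega\|T_\omega\|<\infty\qquad\hbox{and}\qquad T_{\omega x}=R_xT_\omega R_x^{-1}.
$$
Its \emph{rank} is $\rk(T):=\int_\Omega\d\omega\,\|P_\omega\delta_e\|^2$, where $P_\omega$ is the orthogonal
projection onto the closure of $T_\omega\H$.

\begin{Definition}\label{wall}
A bounded selfadjoint operator $B$ in $\H$ is a \emph{wall commutator for $\mu$, with constant $C<\infty$}, if
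there are a covariant family $T$ of selfadjoint operators and a measurable function $\eta:\Omega\to[-1,1]$ such
that the family $J_\omega:=i[H_\mu,T_\omega]$ satisfies $\|T\|\rk(J)\le C$ and
$$
\<f,Bg\>=\int_\Omega\d\omega\,\eta(\omega)\<f,J_\omega g\>\qquad\hbox{for all }f,g\in\H,
$$
the integral being absolutely convergent.
\end{Definition}

No invariance is required of $\eta$. By taking disjoint unions of measure spaces one sees that wall commutators
form a real vector space. For $Z\subset X$, let $\chi_Z$ be the projection onto $\ell^2(Z)$ and let $H_Z$ be the
compression of $H_\mu$ to $\ell^2(Z)$.

\begin{Theorem}\label{walls}
Let $X$ be a countable group, let $\mu=\mu^*\in\M(X)$, and let $B$ be a wall commutator for $\mu$ with constant
$C$.
\begin{enumerate}
\item[(a)] For every compact interval $I$ and every bounded operator $Q$ commuting with all the $R_x$,
$$
\big|\<E(I)Q\delta_e,BE(I)\delta_e\>\big|\le C\,\|Q\|\,|I|.
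$$
\item[(b)] If $B\ge b>0$, then $\H_{\rm s}(H_\mu)=\{0\}$ and the density of $\nu$ is at most $C/b$.
\item[(c)] Suppose that $B\ge b\chi_{X\setminus Z}$, with $b>0$ and $e\notin Z$. Then $\nu(I)^2\le C|I|/b$ for
every compact interval $I$, and outside $\sigma(H_Z)$ the measure $\nu$ has a locally bounded density. In
particular $\H_{\rm p}(H_\mu)=\{0\}$, and $\H_{\rm s}(H_\mu)=\{0\}$ if $\sigma(H_Z)$ is countable.
\end{enumerate}
\end{Theorem}

We list the main consequences. They are proved, in more general forms, in Section~\ref{sec-ex}. The symbol
$\{p,q\}$, with $1/p+1/q<1/2$, denotes the graph of the tiling of the hyperbolic plane by regular $p$-gons, $q$ of
which meet at each vertex.

\begin{Corollary}\label{list}
The adjacency operator of each of the following graphs is purely absolutely continuous:
\begin{enumerate}
\item[(a)] the standard Cayley graph of the fundamental group of a closed orientable surface of genus $g\ge2$,
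for which the density of $\nu$ is at most $g/(2g-2)$;
\item[(b)] the graph $\{p,q\}$ with $p$ even and $q\ge4$, for which the density is at most $q/(2q-8)$ if $q\ge5$;
\item[(c)] the standard Cayley graph of an infinite, finitely generated right-angled Coxeter group;
\item[(d)] the standard Cayley graph of a non-abelian, finitely generated right-angled Artin group, for which the
density is bounded.
\end{enumerate}
\end{Corollary}

\subsection{Comments and remarks}\label{sec-comments}

(A) In the notation of \cite{MT}, the theorem proved there reads $\H_{\rm p}(H_\mu)\subset\K^1_\mu$ and
$\H_{\rm s}(H_\mu)\subset\K^2_\mu$, where $\K^1_\mu\subset\K^2_\mu$. The characters that define $\K^1_\mu$
satisfy Definition~\ref{tame}(a), and for them $V_\Phi=K_\Phi$. So Theorem~\ref{velocity} gives the stronger
inclusion $\H_{\rm s}(H_\mu)\subset\K^1_\mu$ on every LCG. This commuting case is close to known results on weak
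Weyl relations \cite{Arai,RT}. The main novelty of Theorem~\ref{velocity} lies in cases (b) and (c).

\medskip

(B) The operator $V_\Phi$ is an asymptotic velocity: $t^{-1}\e^{itH_\mu}\Phi\e^{-itH_\mu}f\to V_\Phi f$ for $f$
in the domain of $\Phi$. Thus singular states do not move ballistically in the direction $\Phi$. For pure point
Schr\"odinger operators, the absence of ballistic motion is due to Simon \cite{Sim}. Time averages of commutators
were used to prove mixing properties in \cite{Tie}. The functions $\psi_n$ in Section~\ref{sec-average} are
borrowed from the proof of the energy image density property of Bouleau and Hirsch \cite{BH}.

\medskip

(C) The condition $\Phi\mu\in\M(X)$ alone does not suffice, even if $X$ is unimodular and $\mu$ has compact
support. Let $X:=\{\pm1\}^\Z\rtimes\Z$, where the compact group $\{\pm1\}^\Z$ has Haar measure $1$ and the
generator $z$ of $\Z$ acts by $(z^{-1}wz)_n=w_{n+1}$. Put $\Phi(wz^n):=n$. Given numbers $c_n\in(0,1]$, let
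$\kappa$ be the product probability measure with $\int\d\kappa(w)\,w_n=c_n$, and let
$\mu:=\delta_z\ast\kappa+\kappa\ast\delta_{z^{-1}}$. Let $u_0(w):=w_0$ on $\{\pm1\}^\Z$ and $u_0:=0$ elsewhere.
The orthonormal vectors $u_n:=L_z^nu_0$ satisfy $L_wu_n=w_nu_n$, so that
$$
H_\mu u_n=c_nu_{n+1}+c_{n-1}u_{n-1},\qquad\Phi u_n=nu_n.
$$
If $c_n=1$ for all but finitely many $n$, this Jacobi matrix has norm at most $2$ and is therefore purely
absolutely continuous. Its wave operators relative to the free matrix $H_0$ are then unitary. Since
$K_0:=i[H_0,\Phi]$ commutes with $H_0$ and $K_0^2=4-H_0^2$, one gets
$\|K_\Phi(t)u_0\|^2\to4-\|H_\mu u_0\|^2\ge2$.

For fixed $t$, the vector $K_\Phi(t)u_0$ is continuous in $(c_n)$ for the product topology. One can therefore
choose $t_j\to\infty$ and $n_j\to\infty$ inductively so that $\|K_\Phi(t_j)u_0\|\ge1$ for all $j$, when
$c_{\pm n_j}=2^{-j}$ and all other $c_n$ equal $1$. This last Jacobi matrix is a trace class perturbation of a
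direct sum of finite matrices, so $u_0\in\H_{\rm s}(H_\mu)$ by the Kato--Rosenblum theorem. Yet $K_\Phi(t)u_0$
does not tend to $0$.

\medskip

(D) Formally, a wall commutator is $i[H_\mu,A]$ with $A=\int\d\omega\,\eta(\omega)T_\omega$, but this integral is
allowed to diverge. This freedom is essential in Theorem~\ref{walls}(b): for selfadjoint $A$, the inequality
$i[H_\mu,A]\ge b>0$ would make $\|\e^{-isA}H_\mu\e^{isA}\|$ unbounded in $s$.

Compressing a commutator to a short spectral interval goes back to Putnam \cite{Put}. Commutators of finite rank
in the ordinary sense give regularity results in free probability \cite{CS,MSY}. Our walls may be infinite, and
their rank is measured by mass transport \cite{AL}. The new ingredient is the construction, in
Section~\ref{sec-ex}, of families whose commutators add up to a positive operator.

\medskip

(E) We do not settle the tilings $\{p,q\}$ with $p$ odd or $q=3$, nor surface groups with arbitrary generating
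sets.

%------------------------------------------------------------------------------
\section{Proof of the main results}\label{sec-proof}
%------------------------------------------------------------------------------

We begin with an abstract criterion, and then verify its hypothesis for convolution operators.

\subsection{Averaged commutators}\label{sec-average}

Let $H$ and $K$ be bounded selfadjoint operators in a Hilbert space $\H$, and let $E$ be the spectral measure of
$H$. Let $A$ be a selfadjoint operator such that $H\D(A)\subset\D(A)$ and $i(HA-AH)=K$ on $\D(A)$. Put
$K(t):=t^{-1}\int_0^t\d s\,\e^{isH}K\e^{-isH}$.

\begin{Definition}
A vector $g\in\D(A)$ is \emph{regular} if there are a Hilbert space $\G$, commuting bounded selfadjoint operators
$H_1,H_2$ in $\G$, a vector $\xi\in\G$ and a bounded operator $W:\G\to\H$ such that
\begin{equation}\label{regular}
H^jKH^kg=WH_1^jH_2^k\xi\qquad\hbox{for all integers }j,k\ge0.
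\end{equation}
\end{Definition}

\begin{Proposition}\label{criterion}
Assume that the regular vectors and $\ker(H)$ together span a dense subspace of $\H$. Then $K(t)$ has a strong
limit $V$ as $t\to\infty$, and $\H_{\rm s}(H)\subset\ker(V)$.
\end{Proposition}

\begin{proof}
Let $g$ be regular and let $F$ be the joint spectral measure of $(H_1,H_2)$. For a Borel set $\Lambda\subset\R$
put $\Delta_\Lambda:=\{(x,x)\mid x\in\Lambda\}$. Expanding the exponentials and using \eqref{regular}, we find
$$
H^jK(t)g=WH_1^j\,\frac1t\int_0^t\d s\,\e^{is(H_1-H_2)}\xi\ \longrightarrow\ WH_1^jF(\Delta_\R)\xi.
$$
So $v:=\lim K(t)g$ exists, and $H^jv=WH_1^jF(\Delta_\R)\xi$ for all $j$. Compactly supported measures are
determined by their moments, hence
\begin{equation}\label{diagonal}
E(\Lambda)v=WF(\Delta_\Lambda)\xi.
\end{equation}

For $\psi\in C^1(\R)$ let $\psi^{[1]}(x,y):=\int_0^1\d s\,\psi'(sx+(1-s)y)$ be the divided difference. For each
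$f\in\D(A)$ one has
\begin{equation}\label{divided}
i\<f,\psi(H)Ag\>-i\<Af,\psi(H)g\>=\<f,W\psi^{[1]}(H_1,H_2)\xi\>.
\end{equation}
Indeed, for $\psi(x)=x^n$ this follows from \eqref{regular} and $i[H^n,A]=\sum_{j+k=n-1}H^jKH^k$. The general
case follows by polynomial approximation in the $C^1$ norm on a large compact interval.

Let $\Lambda$ be a nonempty compact set of Lebesgue measure zero, and set
$$
\psi_n(x):=\int_{-\infty}^x\d u\,\max\{0,1-n\dist(u,\Lambda)\}.
$$
Then $\psi_n\to0$ uniformly and $0\le\psi_n^{[1]}\le1$. Furthermore $\psi_n^{[1]}$ converges pointwise to the
characteristic function of $\Delta_\Lambda$. In the limit, \eqref{divided} gives $\<f,WF(\Delta_\Lambda)\xi\>=0$
for all $f\in\D(A)$. Thus $E(\Lambda)v=0$ by \eqref{diagonal}, and $v\in\H_{\rm ac}(H)$ by inner regularity.

If $g\in\ker(H)$, then $K(t)g\to E(\{0\})Kg$. This limit vanishes, because $E(\{0\})KE(\{0\})=0$ by the virial
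theorem \cite[Prop.~7.2.10]{ABG}.

Since $\|K(t)\|\le\|K\|$, the strong limit $V$ exists on all of $\H$, and its range lies in $\H_{\rm ac}(H)$. As
$V$ is selfadjoint, it vanishes on $\H_{\rm ac}(H)^\perp=\H_{\rm s}(H)$.
\end{proof}

\subsection{Proof of Theorem \ref{velocity}}

Write $H:=H_\mu$ and $K:=K_\Phi$, and take for $A$ the operator of multiplication by $\Phi$. The identity
$\Phi(x)=\Phi(y)+\Phi(y^{-1}x)$ shows, as in \cite{MT}, that $H$ preserves $\D(\Phi)$ and that
$\Phi Hf=H_{\Phi\mu}f+H\Phi f$ for $f\in\D(\Phi)$. So $i[H,\Phi]=K$. It remains to check the density hypothesis
of Proposition~\ref{criterion} in the three cases of Definition~\ref{tame}.

When $X$ is unimodular we use the right convolution $H':=\int_X\d\mu(y)\,R_y$, that is, $H'f=f\ast\mu$. It is
bounded and selfadjoint, and it commutes with $H$ and $K$.

\medskip

(a) If $K$ commutes with $H$, every $g\in\D(\Phi)$ is regular: take $H_1=H_2=H$, $W=1$ and $\xi=Kg$.

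\medskip

(b) Let $U$ be a compact neighbourhood of $e$ which is invariant under conjugation, and let $1_U$ be its
characteristic function. Since $yU=Uy$ for all $y$, one has $H1_U=H'1_U$. The vector $g:=R_x1_U$ lies in
$\D(\Phi)$ and satisfies
$$
H^jKH^kg=R_xH^j(H')^kK1_U,
$$
so it is regular. If $f$ is orthogonal to all such vectors, then $1_{U^{-1}}\ast f=0$ for every $U$. After
normalization the functions $1_{U^{-1}}$ form an approximate identity, hence $f=0$.

\medskip

(c) Let $\mathfrak n$ be the set of bounded operators that act on $\lone(X)\cap\ltwo(X)$ as $f\mapsto\xi\ast f$
for some $\xi\in\ltwo(X)$. Because $X$ is unimodular, $\mathfrak n$ is a two-sided ideal of the von Neumann
algebra generated by the $L_y$. (It is the ideal of square integrable elements for the Plancherel trace, see
\cite[Sec.~13.10]{Dix}.)

Let $\varphi\in C^\infty_{\rm c}(\R)$ vanish on $[-\epsilon,\epsilon]$ for some $\epsilon>0$, and put
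$P:=E(\R\setminus[-\epsilon,\epsilon])$. Then $P=GH$, where $G=PG$ is a Borel function of $H$ with
$\|G\|\le1/\epsilon$. Write $a=a_1+a_2$ with $a_1\in C_{\rm c}(X)$ and $\|a_2\|_1<\epsilon$. Then
$P(1-GH_{a_2})=GH_{a_1}$, and therefore
$$
P=GH_{a_1}(1-GH_{a_2})^{-1}\in\mathfrak n.
$$
So $K\varphi(H)=K\varphi(H)P$ is the convolution by some $\xi\in\ltwo(X)$.

Take $g_0\in C_{\rm c}(X)$ and $g:=\varphi(H)g_0$. The bound $\|[\e^{isH},\Phi]\|\le|s|\,\|K\|$ and Fourier
inversion show that $g\in\D(\Phi)$. By associativity of convolution,
$$
H^jKH^kg=H^j\big(\xi\ast(H^kg_0)\big)=\big(H^j(H')^k\xi\big)\ast g_0.
$$
The map $Wf:=f\ast g_0$ is bounded in $\H$, so $g$ is regular. As $\varphi$ and $g_0$ vary, these vectors span a
dense subspace of $\ker(H)^\perp$. This completes the proof.\qed

\subsection{Proof of Theorem \ref{walls}}

We need two properties of the rank. They are standard for traces on von Neumann algebras, and we include the
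short proof.

\begin{Lemma}\label{rank}
Let $Y,Y',Y''$ be covariant families over $\Omega$. Then $\rk(Y'YY'')\le\rk(Y)$ and
$$
\int_\Omega\d\omega\,|\<\delta_e,Y_\omega\delta_e\>|\le\|Y\|\rk(Y).
$$
\end{Lemma}

\begin{proof}
Let $U_\omega$ be the partial isometry in the polar decomposition of $Y_\omega$. It is the strong limit of
$Y_\omega(Y_\omega^*Y_\omega+1/n)^{-1/2}$, so $U$ is a covariant family. In particular
$\<\delta_x,U_\omega\delta_e\>=\<\delta_e,U_{\omega x^{-1}}\delta_{x^{-1}}\>$, and the invariance of the measure
gives
$$
\int_\Omega\d\omega\,\|U_\omega\delta_e\|^2
=\sum_{x\in X}\int_\Omega\d\omega\,|\<\delta_e,U_\omega\delta_{x^{-1}}\>|^2
=\int_\Omega\d\omega\,\|U_\omega^*\delta_e\|^2.
$$
This means that $\rk(Y^*)=\rk(Y)$. Multiplying on the right does not enlarge the range, so it does not increase
the rank. By taking adjoints, neither does multiplying on the left.

Finally, $Y_\omega=U_\omega U_\omega^*Y_\omega U_\omega^*U_\omega$ implies
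$|\<\delta_e,Y_\omega\delta_e\>|\le\|Y\|\,\|U_\omega^*\delta_e\|\,\|U_\omega\delta_e\|$. The second claim follows
from the Cauchy--Schwarz inequality on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walls}]
(a) Let $\lambda$ be the midpoint of $I$ and put $P:=E(I)$. Then
$$
PJ_\omega P=i\big[(H_\mu-\lambda)P,PT_\omega P\big]\qquad\hbox{and}\qquad\|(H_\mu-\lambda)P\|\le|I|/2.
$$
The operators $P$ and $Q^*$ commute with the $R_x$, so they define constant covariant families. Hence
$Y_\omega:=Q^*PJ_\omega P$ is covariant, with $\|Y\|\le\|Q\|\,\|T\|\,|I|$ and $\rk(Y)\le\rk(J)$. By
Lemma~\ref{rank},
$$
|\<PQ\delta_e,BP\delta_e\>|\le\int_\Omega\d\omega\,|\<\delta_e,Y_\omega\delta_e\>|\le C\,\|Q\|\,|I|.
$$

(b) The vector $f:=E(I)\delta_e$ satisfies $\|f\|^2=\nu(I)$. Part (a) with $Q=1$ gives $b\,\nu(I)\le C|I|$ for
every compact interval $I$, which is the claim.

(c) Split the same vector as $f=f_1+f_2$, with $f_1:=\chi_Zf$. Part (a) gives $\|f_2\|^2\le C|I|/b$. Since
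$\nu(I)=f(e)=f_2(e)$, we obtain $\nu(I)^2\le C|I|/b$. In particular $\nu$ has no atoms.

If $Z$ is empty, the rest follows from (b). Otherwise assume that $d:=\dist(\lambda,\sigma(H_Z))$ is positive.
From
$$
(H_Z-\lambda)f_1=\chi_Z(H_\mu-\lambda)f-\chi_ZH_\mu f_2
$$
and $\|f\|\le1$ we get $d\|f_1\|\le|I|+\|H_\mu\|\,\|f_2\|$. Therefore
$$
\nu(I)=\|f_1\|^2+\|f_2\|^2\le\Big[d^{-2}\big(|I|^{1/2}+\|H_\mu\|(C/b)^{1/2}\big)^2+C/b\Big]|I|.
$$
So $\nu$ has a locally bounded density outside $\sigma(H_Z)$. If $\sigma(H_Z)$ is countable, it is $\nu$-null
because $\nu$ has no atoms.
\end{proof}

%------------------------------------------------------------------------------
\section{Examples}\label{sec-ex}
%------------------------------------------------------------------------------

From now on $X$ is countable and discrete. We identify $\mu$ with a function $a=a^*\in\ell^1(X)$, so that
$H_a\delta_x=\sum_ya(y)\delta_{yx}$.

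\subsection{Groups with real characters}

The functional $\tau(Y):=\<\delta_e,Y\delta_e\>$ is a trace on the von Neumann algebra generated by the $L_y$.
If $Q$ belongs to this algebra and commutes with $H_a$, then $\tau(QK_\Phi(t))$ does not depend on $t$. Hence
\begin{equation}\label{trace}
\tau(QV_\Phi)=\tau(QK_\Phi).
\end{equation}
The operator $V_\Phi$ itself commutes with $H_a$, since $\|[H_a,K_\Phi(t)]\|\le2\|K_\Phi\|/t$. The next result
shows that Theorem~\ref{walls} is a quantitative form of Theorem~\ref{velocity}.

\begin{Proposition}
Let $\Phi$ be a real character with $|\Phi|\le\rho$ on $\supp(a)$. Then $K_\Phi$ is a wall commutator with
constant $\rho$, and for every compact interval $I$,
$$
\<\delta_e,|V_\Phi|E(I)\delta_e\>\le\rho\,|I|.
$$
\end{Proposition}

\begin{proof}
Take $\Omega:=\R$ with the Lebesgue measure, the action $\omega x:=\omega+\Phi(x)$, and $\eta:=1$. Let $T_\omega$
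be the multiplication by $\frac12\sgn(\Phi-\omega)$. Then
$$
\<\delta_y,J_\omega\delta_x\>=\tfrac i2\,a(yx^{-1})\big[\sgn(\Phi(x)-\omega)-\sgn(\Phi(y)-\omega)\big].
$$
The integral over $\omega$ is $-i(\Phi a)(yx^{-1})=\<\delta_y,K_\Phi\delta_x\>$, and the integral of the modulus
is $|(\Phi a)(yx^{-1})|$. The range of $J_\omega$ consists of functions supported in $\{|\Phi-\omega|\le\rho\}$,
so $\rk(J)\le2\rho$. This proves the first claim. For the second, apply Theorem~\ref{walls}(a) with
$Q=\sgn(V_\Phi)$, and \eqref{trace} with $Q=\sgn(V_\Phi)E(I)$.
\end{proof}

\begin{Example}
Let $a$ have finite support. Suppose that $z$ is a central element with $\Phi(z)\ne0$, and that
$a^{\ast n}(z)\ne0$ for some $n\ge1$. By \eqref{trace} and the trace property,
$$
n\,\tau(L_z^{-1}H_a^{n-1}V_\Phi)=\tau\big(L_z^{-1}\,i[H_a^n,\Phi]\big)=-i\Phi(z)a^{\ast n}(z)\ne0.
$$
Thus $V_\Phi\ne0$, and $\H_{\rm ac}(H_a)\ne\{0\}$ by Theorem~\ref{velocity}. This applies to the adjacency
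operator of every finite symmetric generating set of an infinite braid group, or of $G\times\Z$ with $G$ finitely
generated. In the corresponding result \cite[Prop.~4.2]{MT}, the group and the main part of the measure have to
be central.
\end{Example}

\subsection{Coxeter groups}

Let $(X,S)$ be a Coxeter system with $S$ finite, with length function $\ell$, and let $m_{st}$ be the order of
$st$. A \emph{reflection} is a conjugate of an element of $S$. A subset of $S$ is \emph{spherical} if it
generates a finite group. For $x\in X$ and a reflection $r$ we put
$$
D(x):=\{s\in S\mid\ell(sx)<\ell(x)\},\qquad\varepsilon_r(x):=\sgn\big(\ell(xr)-\ell(x)\big)\in\{\pm1\}.
$$
We use two classical facts, see \cite[Ch.~1--2]{BB} or \cite[Ch.~4]{Dav}.
\begin{enumerate}
\item[(C1)] For $s\in S$, one has $\varepsilon_r(sx)\ne\varepsilon_r(x)$ if and only if $sx=xr$.
\item[(C2)] Every subset $S'$ of $D(x)$ is spherical, and $x=x_0y$ with $\ell(x)=\ell(x_0)+\ell(y)$, where $x_0$
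is the longest element of the group generated by $S'$.
\end{enumerate}
Applying (C2) to $sx$ and $S'=\{s,t\}$, with $x_0=sts\cdots$ of length $m_{st}$, we get a third one.
\begin{enumerate}
\item[(C3)] If $s\notin D(x)$ and $t\in D(sx)\setminus\{s\}$, then $t\in D(x)$. If moreover $m_{st}\ge3$, then
$s\in D(tx)$.
\end{enumerate}

The key observation is that the Laplacian of the length function is a wall commutator.

\begin{Lemma}\label{length}
Let $a$ be real and supported in $S$, and let $w:S\to[-1,1]$ take equal values on conjugate generators. Then the
multiplication by
$$
\beta(x):=\sum_{s\in S}w(s)a(s)\big(\ell(sx)-\ell(x)\big)
$$
is a wall commutator for $a$, with constant $|S|/2$.
\end{Lemma}

\begin{proof}
Let $\Omega$ be the set of pairs $(r,\varepsilon)$, where $r$ is a reflection and $\varepsilon=\pm\varepsilon_r$,
with the counting measure. By (C1) and the connectedness of the Cayley graph, $\pm\varepsilon_r$ are exactly the
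functions $X\to\{\pm1\}$ that change sign along the edges $\{x,sx\}$ with $sx=xr$ and along no others. Hence
$$
(r,\varepsilon)y:=\big(y^{-1}ry,\varepsilon(\,\cdot\,y^{-1})\big)
$$
defines a right action of $X$ on $\Omega$. For $\omega=(r,\varepsilon)$ put
$$
T_\omega\delta_x:=-\tfrac i4\,\varepsilon(x)\,\delta_{xr}.
$$
This family is covariant and $\|T\|=1/4$. Each $T_\omega$ is selfadjoint, because
$\varepsilon(xr)=-\varepsilon(x)$. By (C1),
$$
J_\omega\delta_x=\tfrac14\sum_{s\in S}a(s)\big(\varepsilon(x)-\varepsilon(sx)\big)\delta_{sxr}
=\tfrac12\,\varepsilon(x)\,a(xrx^{-1})\,\delta_x.
$$
So $J_\omega$ is the multiplication by a function, which vanishes at $e$ unless $r\in S$. Thus $\rk(J)\le2|S|$.

Extend $w$ to all reflections by conjugation, and set $\eta(r,\varepsilon):=w(r)\varepsilon(e)$. Since
$\varepsilon_r(e)=1$,
$$
\sum_{\omega\in\Omega}\eta(\omega)J_\omega\delta_x=\sum_rw(r)\,\varepsilon_r(x)\,a(xrx^{-1})\,\delta_x.
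$$
Only the reflections $r=x^{-1}sx$ with $s\in S$ contribute, and for them $\varepsilon_r(x)=\ell(sx)-\ell(x)$. So
the sum equals $\beta(x)\delta_x$. Absolute convergence holds because
$\sum_\omega|\<f,J_\omega g\>|\le\|a\|_1\|f\|\,\|g\|$.
\end{proof}

\begin{Proposition}\label{coxeter}
Let $k$ be the largest cardinality of a spherical subset of $S$, and assume that $|S|>2k$. Let $a$ be real, with
$\supp(a)=S$, and equal on conjugate generators. Put $a_0:=\min_S|a|$. Then $H_a$ is purely absolutely
continuous, and the density of $\nu$ is at most
$$
\frac{|S|}{2a_0(|S|-2k)}\,.
$$
\end{Proposition}

\begin{proof}
With $w:=a_0/a$, Lemma~\ref{length} and (C2) give $\beta(x)=a_0(|S|-2|D(x)|)\ge a_0(|S|-2k)$. Now apply
Theorem~\ref{walls}(b).
\end{proof}

For $|S|=2k$ the density can be unbounded, as the infinite dihedral group shows. Absolute continuity, however,
needs no such condition when $X$ is infinite and \emph{right-angled}, that is, when $m_{st}\in\{2,\infty\}$ for
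$s\ne t$. The next result contains Corollary~\ref{list}(c).

\begin{Proposition}\label{right}
Let $(X,S)$ be right-angled with $X$ infinite, and let $a$ be real with $\supp(a)=S$. Then $H_a$ is purely
absolutely continuous.
\end{Proposition}

\begin{proof}
Let $\Gamma$ be the graph on $S$ whose edges are the pairs $\{s,t\}$ with $m_{st}=\infty$. The group $X$ is the
direct product of the groups generated by the components of $\Gamma$, and $\nu$ is the convolution of the
corresponding measures. A convolution is absolutely continuous as soon as one factor is. So we may assume that
$\Gamma$ is connected and $|S|\ge2$. If $|S|=2$, then $H_a$ is a periodic Jacobi matrix on $\Z$ with nonzero
off-diagonal entries, and the result is classical. Assume that $|S|\ge3$.

Distinct generators are not conjugate, since they differ in the abelianization. We may thus take
$w(s):=c\deg_\Gamma(s)/a(s)$ in Lemma~\ref{length}, with $c>0$ small. By (C2), no edge of $\Gamma$ is contained
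in $D(x)$. Hence
$$
\beta(x)=c\sum_{{\rm edges}\ \{s,t\}}\big(\ell(sx)+\ell(tx)-2\ell(x)\big)
=2c\,\#\{\hbox{edges disjoint from }D(x)\}.
$$
So $\beta\ge2c\chi_{X\setminus Z}$, where $Z$ is the set of $x$ such that every edge has exactly one endpoint in
$D(x)$. Clearly $e\notin Z$. For $x\in Z$, the sets $D(x)$ and $S\setminus D(x)$ form a bipartition of $\Gamma$,
and a connected graph has at most one bipartition.

Suppose that $x$ and $sx$ both lie in $Z$, with $s\notin D(x)$. Since $s\in D(sx)$, we must have
$D(sx)=S\setminus D(x)$. Then (C3) forces $D(sx)=\{s\}$. As $|S|\ge3$, at most one class of the bipartition is a
singleton. Therefore all the edges of the Cayley graph inside $Z$, if there are any, have the same label $s$, and
they are pairwise disjoint. It follows that $\sigma(H_Z)\subset\{0,\pm a(s)\}$, and Theorem~\ref{walls}(c)
applies.
\end{proof}

\subsection{Hyperbolic tilings and surface groups}

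The spectral measure of an adjacency operator depends only on the graph. We are thus free to realize the graph as
a Cayley graph of a convenient group.

\begin{proof}[Proof of Corollary \ref{list}(a) and (b)]
Let $p$ be even and $q\ge4$. The tiling dual to $\{p,q\}$ consists of regular $q$-gons with angles $2\pi/p$. By
Poincar\'e's theorem \cite[Ch.~6]{Dav}, the reflections in the sides of one of them form a Coxeter system
$(X,S)$, and $X$ acts simply transitively on the $q$-gons. Here $m_{st}=p/2$ for adjacent sides and
$m_{st}=\infty$ for non-adjacent ones. So $\{p,q\}$ is the Cayley graph of $(X,S)$, with $|S|=q$ and $k=2$. For
$q\ge5$, Proposition~\ref{coxeter} bounds the density by $q/(2q-8)$.

Now let $q=4$, so that $p/2\ge3$. Lemma~\ref{length} with $w=1$ gives
$$
\beta(x)=4-2|D(x)|,\qquad\hbox{so}\qquad\beta\ge2\chi_{X\setminus Z}\quad\hbox{with }Z:=\{x\mid|D(x)|=2\}.
$$
We claim that no two points of $Z$ are adjacent. Suppose that $x,sx\in Z$ with $s\notin D(x)$, and write
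$D(sx)=\{s,t\}$. By (C3), $t\in D(x)$ and $s\in D(tx)$. Write $D(x)=\{t,u\}$, so that $u\ne s$. Applying (C3) to
the element $tx$ and the generator $t$, we get $u\in D(tx)$. By (C2), the three pairs $\{s,t\}$, $\{t,u\}$ and
$\{s,u\}$ are spherical. But a quadrilateral does not have three pairwise adjacent sides. This proves the claim.
Hence $H_Z=0$, and Theorem~\ref{walls}(c) completes the proof of (b).

The Cayley graph of $\<a_1,b_1,\ldots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\>$ is $\{4g,4g\}$. So (a) is the case
$p=q=4g$ of (b).
\end{proof}

\subsection{Graph products}

Let $\Gamma$ be a finite simple graph, with a countable group $G_v$ attached to each vertex $v$. The
\emph{graph product} $X$ is obtained from the free product of the $G_v$ by making $G_u$ and $G_v$ commute
whenever $u$ and $v$ are adjacent. Take $a_v=a_v^*\in\ell^1(G_v)$ and put $a:=\sum_va_v$. Let $h_v$ be the
convolution by $a_v$ in $\ell^2(G_v)$. Let $\alpha_v$ be the largest mass of an atom of the spectral measure of
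$h_v$ at $\delta_e$, with $\alpha_v=0$ if there is no atom.

\begin{Proposition}\label{product}
Assume that there are numbers $w_v\ge0$ such that
$$
\sum_vw_v(1-\alpha_v)>\sum_{v\in D}w_v\qquad\hbox{for every clique $D$ of }\Gamma.
$$
Then $H_a$ is purely absolutely continuous and $\nu$ has a bounded density. This holds in particular if
$\alpha_u+\alpha_v<1$ for two distinct non-adjacent vertices $u,v$.
\end{Proposition}

For a free product of two groups this is a case of Belinschi's theorem on free additive convolution \cite{Bel},
which was proved by complex analysis. We start with a lemma on a single operator.

\begin{Lemma}\label{local}
Let $h$ be a bounded selfadjoint operator and let $\pi$ be the projection onto a unit vector. Let $\alpha$ be the
largest mass of an atom of the spectral measure of this vector. For each $\epsilon>0$ there is a selfadjoint
operator $\theta$ of finite rank such that $i[h,\theta]\ge\pi-\alpha-\epsilon$.
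\end{Lemma}

\begin{proof}
Put $\pi_s:=\e^{ish}\pi\e^{-ish}$ and $\theta_t:=-\int_0^t\d s\,(1-s/t)\,\pi_s$. An integration by parts gives
$$
i[h,\theta_t]=\pi-\frac1t\int_0^t\d s\,\pi_s.
$$
By the mean ergodic theorem in the Hilbert--Schmidt class, the last average converges in norm to
$\sum_\lambda P_\lambda\pi P_\lambda$, where the $P_\lambda$ are the eigenprojections of $h$. This limit has norm
$\alpha$. Hence $i[h,\theta_t]\ge\pi-\alpha-\epsilon/2$ for large $t$. Since $\theta_t$ is compact, it suffices
to approximate it in norm by a selfadjoint operator of finite rank.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
We use Green's normal form theorem \cite{Gre}. A \emph{syllable} is a nontrivial element of some $G_v$, and a
\emph{shuffle} exchanges two consecutive syllables attached to adjacent vertices. A word is \emph{reduced} if
shuffles cannot bring two syllables of the same $G_v$ together. The theorem says that each $x\in X$ is
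represented by a reduced word, unique up to shuffles. Let $D(x)$ be the set of $v$ such that some reduced word
for $x$ begins with a syllable of $G_v$. It is a clique, possibly empty.

Fix a vertex $v$. Let $N$ be the subgroup generated by the $G_u$ with $u$ adjacent to $v$, and put
$\Sigma:=\{x\mid v\notin D(x^{-1})\}$. Thus $x\notin\Sigma$ exactly when a reduced word for $x$ contains a
syllable of $G_v$ followed only by syllables from $N$. Multiplication by a syllable adds, modifies or deletes one
syllable at the corresponding end of a suitable reduced word. This gives the following facts.
\begin{enumerate}
\item[(G1)] The map $\Sigma\times G_v\ni(x,g)\mapsto xg\in X$ is bijective.
\item[(G2)] $\Sigma N=\Sigma$. In particular $N\subset\Sigma$.
\item[(G3)] If $x\in\Sigma$ and $g\in G_u$, then $gx\in\Sigma$, except possibly when $u=v$ and $x\in N$. In that
case $gx=xg$.
\end{enumerate}
By (G1) we may identify $\H$ with $\ell^2(\Sigma)\otimes\ell^2(G_v)$. By (G3) there is a bounded operator
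$\widetilde H$ in $\ell^2(\Sigma)$ such that
\begin{equation}\label{tensor}
H_a=\widetilde H\otimes1+\chi_N\otimes h_v.
\end{equation}

Let $\theta$ be given by Lemma~\ref{local} for $h_v$ and the vector $\delta_e$, and put $j:=i[h_v,\theta]$. By
(G2), and because $N$ commutes with $G_v$, the operator $1\otimes\theta$ commutes with $R_n$ for all $n\in N$.
Therefore
$$
T_{Ny}:=R_y(1\otimes\theta)R_y^{-1}
$$
is a well-defined covariant family over $\Omega:=N\backslash X$, with the counting measure.

Extend $j$ by zero from $\ell^2(G_v)$ to $\H$, and put $j_z:=R_zjR_z^{-1}$. This operator acts in
$\ell^2(G_vz)$. By \eqref{tensor} one has $J_N=\chi_N\otimes j=\sum_{n\in N}j_n$, and hence
$J_\omega=\sum_{z\in\omega}j_z$ for every coset $\omega$. These sums are orthogonal, as $G_v\cap N=\{e\}$. If
$P$ is the projection onto the range of $j$, it follows that
$$
\rk(J)=\sum_{z\in X}\|P\delta_{z^{-1}}\|^2=\dim(j\H)<\infty.
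$$

By (G2), the set $\Sigma^{-1}=\{x\mid v\notin D(x)\}$ is a union of cosets $\omega\in\Omega$. Let $\eta$ be $1$
on these cosets and $0$ on the others. By (G1), the sets $G_vz$ with $z\in\Sigma^{-1}$ form a partition of $X$.
So $B_v:=\sum_{z\in\Sigma^{-1}}j_z$ is an orthogonal sum and a wall commutator. By the choice of $\theta$,
$$
B_v\ge\chi_{\Sigma^{-1}}-\alpha_v-\epsilon.
$$
The wall commutator $\sum_vw_vB_v$ is thus bounded below by the multiplication by
$$
x\longmapsto\sum_vw_v(1-\alpha_v-\epsilon)-\sum_{v\in D(x)}w_v.
$$
For small $\epsilon$ this function has a positive lower bound, and Theorem~\ref{walls}(b) applies. For the last
assertion, take $w_u=w_v=1$ and let all other weights be zero.
\end{proof}

\begin{Example}
A right-angled Artin group is a graph product of copies of $\Z$. It is non-abelian exactly when $\Gamma$ has two
distinct non-adjacent vertices $u,v$. If $a_u$ and $a_v$ have finite support and are not multiples of $\delta_e$,
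their Fourier transforms are nonconstant trigonometric polynomials, so $\alpha_u=\alpha_v=0$. Then $H_a$ is purely
absolutely continuous with a bounded density, whatever the functions at the other vertices. This proves
Corollary~\ref{list}(d).
\end{Example}

\end{document}
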